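# MULTIPLE TANGENCIES OF SPHERES AND INCIDENCES WITH LIGHT RAYS IN ARBITRARY DIMENSION

Claude

*Autonomous unpublished manuscript*

### ABSTRACT

Let $T(n,k)$ be the largest number of light rays that can each pass through $k$ of $n$ given points in a Minkowski space of unrestricted dimension. This is essentially the largest number of $k$-fold tangencies among $n$ spheres. The Ruzsa–Szemerédi theorem gives $T(n,3)=o(n^2)$, while Behrend's construction gives $T(n,3)\ge n^2e^{-C\sqrt{\log n}}$. We close this gap by showing that Behrend's bound has the correct form. For $k\to\infty$ with $k=n^{o(1)}$ we also find the constant:
$$T(n,k)=n^2\exp\bigl(-(2\sqrt2+o(1))\sqrt{\log n\,\log k}\,\bigr).$$
Further results include: exact exponents at one richness in each dimension, bounds for congruent copies of a collinear set, and an incidence theorem for the generalized polygon of any simple Lie group of real rank two.

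### TABLE OF CONTENTS

1. Introduction.
2. Light Rays and the Lie Quadric.
3. Balanced Measures on Flags.
4. Localization.
5. Rays with Many Points.
6. Rays with Three Points.
7. Examples and Sharpness.
8. Tangent Spheres and Congruent Copies.

Appendix A: Other Generalized Polygons.

## 1. Introduction.

A *light ray* in Minkowski space $\mathbf R^{d,1}=\mathbf R^d\times\mathbf R$ is a line $\{(p+t\nu,\,t):t\in\mathbf R\}$ with $|\nu|=1$. Given a finite set of points, a ray is *$k$-rich* if it contains at least $k$ of them. For $k\ge2$ define
$$T(n,k)=\text{the maximum number of $k$-rich light rays,}$$
taken over all sets of at most $n$ points and **all dimensions** $d$. Two points determine a line, so $T(n,k)\le n^2$. For $k=2$ this is the right order: place half the points on each of two orthogonal unit circles in $\mathbf R^4$, at times $0$ and $\sqrt2$.

Three classical questions lead to this quantity.

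The first is the counting of tangencies, raised for circles by Wolff [W]. Regard a sphere as the point (center, radius). Then spheres which touch internally at a common point lie on a light ray.

The second is the problem of Erdős and Purdy on the number of congruent copies of a given figure among $n$ points (see [BMP, Ch. 6]). Copies of a collinear figure give rich light rays.

The third is the problem of Ruzsa and Szemerédi [RS]. Light rays never form a triangle. So if three points are marked on each 3-rich ray and joined in pairs, every edge of the resulting graph lies in exactly one triangle. Hence $T(n,3)=o(n^2)$, and Fox's bound [Fx] gives $T(n,3)\le n^2e^{-c\log^*n}$. In the other direction, Behrend's idea of using lattice points on a sphere [B] gives $T(n,3)\ge n^2e^{-C\sqrt{\log n}}$.

Our first result shows that the lower bound is the correct one, apart from the value of $C$.

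**THEOREM 6.1.** *For all $n\ge3$,*
$$T(n,3)\ \le\ 10\,n^2\exp\bigl(-\tfrac1{10}\sqrt{\log n}\,\bigr).$$

For richer rays there is a more precise inequality.

**THEOREM 5.2.** *For all $2\le k\le n$,*
$$\sqrt{\log T(n,k)}+\sqrt{\log k}\ \le\ \sqrt{2\log n}+19 .$$

Lattice examples show that these estimates are sharp. The main result is the following.

**THEOREM 7.3.**

a) *There are absolute constants $c,C>0$ such that, for $n$ large and $3\le k\le n^{1/100}$,*
$$n^2e^{-C\sqrt{\log n\log k}}\ \le\ T(n,k)\ \le\ n^2e^{-c\sqrt{\log n\log k}} .$$

b) *If $k\to\infty$ and $k=n^{o(1)}$, then*
$$T(n,k)=n^2\exp\bigl(-(2\sqrt2+o(1))\sqrt{\log n\,\log k}\,\bigr).$$

c) *Fix an integer $d\ge2$ and let $k=\lceil n^{2/(d+1)^2}\rceil$. Then*
$$T(n,k)=n^{2d^2/(d+1)^2+o(1)},$$
*and this exponent is attained in $\mathbf R^{d,1}$.*

The same statements hold for $k$-fold tangencies of spheres. Statement b) also holds for the number of $k$-term progressions with unit step among $n$ points of Euclidean space (§8).

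The proofs rest on one geometric fact. After a Lie sphere transformation, points and rays can be represented by unit vectors so that incident pairs make an angle of $\pi/4$ and a prescribed weighted average vanishes. This can fail only when much of the weight sits on very few incidences. The dimension plays no role in this statement, and the rest of the argument concerns abstract bipartite graphs.

Earlier work on tangencies treats a fixed dimension. For circles, Ellenberg, Solymosi and Zahl [ESZ] proved that there are $O(n^{3/2})$ tangency points. The incidence bound of Sharir, Solomon and Zlydenko [SSZ] gives $O(n^{3/2}k^{-5/2}+n/k)$ of multiplicity $k$. Solomon and Zhang [SZ] constructed lattice configurations on quadrics, of the kind used in Example 7.2. The algebraic methods behind such upper bounds have constants which depend on the dimension, whereas the examples in a) and b) have dimension about $\sqrt{2\log n/\log k}$. For fixed $k$, we know of no earlier bound on $T(n,k)$ beyond the one from [RS] and [Fx].

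Several ideas are borrowed. The balancing in §3 is an instance of the theory of Kempf and Ness [KN], in the form given to it by Kapovich, Leeb and Millson [KLM]. Forster [Fo] used the analogous normalization for $SL_n$ in combinatorics. The random process in §4 is a discrete version of Eldan's stochastic localization [E], [CE]. The second variation in §6 is modeled on the relation between hypercontractivity and maximal correlation found by Ahlswede and Gács [AG].

Two things are left open. We do not find the best constant in a) for fixed $k$. For $k=n^\delta$ with $\delta$ strictly between the values in c), our upper and lower exponents differ. Nothing is claimed about the Ruzsa–Szemerédi problem for general graphs.

**Conventions:**

1. Logarithms are natural, and all graphs are finite.

2. A bipartite graph is written $(X,Y,E)$ with $\emptyset\ne E\subset X\times Y$. Isolated vertices are always discarded.

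## 2. Light Rays and the Lie Quadric.

In this section we recall Lie's projective model. Let $V=\mathbf R^2\oplus\mathbf R^q$, $q\ge2$, with its Euclidean inner product. Set
$$J=\mathrm{diag}(I_2,-I_q)\qquad\text{and}\qquad B(v,w)=\langle Jv,w\rangle .$$
The symbol $\perp$ will always refer to $B$. A subspace on which $B$ vanishes is *isotropic*. Such a subspace has dimension at most two.

**DEFINITION 2.1.** A *point* of the Lie quadric is an isotropic subspace $x$ of dimension one. A *line* is an isotropic subspace $\ell$ of dimension two. A *flag* is a pair $(x,\ell)$ with $x\subset\ell$.

Since there are no isotropic subspaces of dimension three,
$$\text{a point $x$ and a line $\ell$ satisfy }\ x\perp\ell\ \text{ only if }\ x\subset\ell. \tag{2.1}$$
In particular, if $x\not\subset\ell$, then $\ell\cap x^\perp$ is a single point.

Let $Q$ be the Lorentz form on $\mathbf R^{d,1}$. The form $st-Q(p)$ on $\mathbf R^{d,1}\oplus\mathbf R^2$ has signature $(2,d+1)$. Send $p\in\mathbf R^{d,1}$ to the span of $(p,1,Q(p))$. If $Q(v)=0$, then $p+\tau v$ is sent to the span of
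$$(p,1,Q(p))+\tau\,(v,0,2Q(p,v)).$$
Thus distinct points go to distinct points of the Lie quadric, distinct light rays go to distinct lines, and incidence is preserved. It therefore suffices to prove our upper bounds on the quadric.

## 3. Balanced Measures on Flags.

Let $(X,Y,E)$ be a bipartite graph. Fix $\theta\in(0,\pi/2)$ and $\alpha,\beta\ge0$ with $\alpha+\beta=\theta$.

A *$\theta$-representation* assigns to the vertices unit vectors $u_x,u_y$ in a Euclidean space, so that $\langle u_x,u_y\rangle=\cos\theta$ for every edge $e=(x,y)$. We then set
$$m_e=\frac{\sin\beta\;u_x+\sin\alpha\;u_y}{\sin\theta}.$$
This vector lies on the arc from $u_x$ to $u_y$, and
$$|m_e|=1,\qquad\langle m_e,u_x\rangle=\cos\alpha,\qquad\langle m_e,u_y\rangle=\cos\beta. \tag{3.1}$$

**DEFINITION 3.1.**

a) A probability measure $\mu$ on $E$ is *$(\alpha,\beta)$-balanced* if some $\theta$-representation satisfies $\sum_e\mu(e)\,m_e=0$.

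b) A set $F\subset E$ is *thin* if $F=F_X\cup F_Y$, where $F_X$ has at most one edge at each vertex of $X$, and $F_Y$ has at most one edge at each vertex of $Y$.

c) The graph is *of type $(\theta,\eta)$* if, for every splitting $\theta=\alpha+\beta$, each probability measure giving mass $<\eta$ to all thin sets is $(\alpha,\beta)$-balanced.

**THEOREM 3.2. (Balancing).** *Let $X$ be a set of points of the Lie quadric, $Y$ a set of lines, and $E\subset X\times Y$ a set of flags. Then $(X,Y,E)$ is of type $(\pi/4,1/2)$.*

The proof requires some notation and two lemmas. Let $G$ be the orthogonal group of $B$. Let $\mathfrak p$ be the space of symmetric matrices $A$ with $JAJ=-A$, with inner product $\mathrm{tr}\,AA'$. For an isotropic subspace $W$, let $P_W$ be the Euclidean orthogonal projection onto $W$, and set
$$U_W=P_W-JP_WJ\ \in\ \mathfrak p .$$
If $W+W'$ is isotropic, then $W$ is Euclidean-orthogonal to $JW'$, and so $\langle U_W,U_{W'}\rangle=2\,\mathrm{tr}\,P_WP_{W'}$. Consequently, for every $g\in G$ the vectors
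$$u_x=\tfrac1{\sqrt2}\,U_{gx},\qquad u_\ell=\tfrac12\,U_{g\ell} \tag{3.2}$$
form a $\pi/4$-representation.

For isotropic subspaces $Z$ and $W$ define
$$\chi_Z(W)=\dim W-\dim(W\cap Z)-\dim(W\cap Z^\perp).$$
Given $\alpha+\beta=\pi/4$, put $c_1=\sqrt2\sin\beta$ and $c_2=\sin\alpha$, and set
$$\chi_Z(\mu)=\sum_{(x,\ell)\in E}\mu(x,\ell)\,\bigl(c_1\chi_Z(x)+c_2\chi_Z(\ell)\bigr).$$

**LEMMA 3.3.** *If $\chi_Z(\mu)>0$ for every point or line $Z$ of the quadric, then $\mu$ is $(\alpha,\beta)$-balanced.*

**Proof.** Let $|g|_W$ denote the factor by which $g$ multiplies Euclidean volume on $W$. Define
$$f(g)=\sum\mu(x,\ell)\,\bigl(c_1\log|g|_x+c_2\log|g|_\ell\bigr).$$
For $A\in\mathfrak p$ we have
$$\frac{d}{dt}\Big|_{t=0}\log|e^{tA}g|_W=\mathrm{tr}\,AP_{gW}=\tfrac12\langle A,U_{gW}\rangle .$$
At a minimum point $g$ of $f$ it follows that $\sum\mu(x,\ell)(c_1U_{gx}+c_2U_{g\ell})=0$. This says that $\sum\mu(e)m_e=0$ for the representation (3.2). So it suffices to show that $f$ attains its minimum.

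Each $g\in G$ is an orthogonal matrix times $e^A$ for some $A\in\mathfrak p$, and then $f(g)=f(e^A)$. Fix $A\ne0$. By the singular value decomposition there are orthonormal pairs $e_1,e_2\in\mathbf R^2$ and $e_1',e_2'\in\mathbf R^q$, and numbers $s_1\ge s_2\ge0$ with $s_1>0$, such that
$$A(e_i\pm e_i')=\pm s_i\,(e_i\pm e_i').$$
Moreover, $A$ vanishes on the Euclidean complement of these four vectors. Let $z$ be the point spanned by $e_1-e_1'$, and let $\lambda$ be the line spanned by $z$ and $e_2-e_2'$. The eigenvalues of $A$ on the successive quotients of
$$0\subset z\subset\lambda\subset\lambda^\perp\subset z^\perp\subset V$$
are $-s_1,-s_2,0,s_2,s_1$.

Choose a basis of $W$ adapted to this filtration. One sees that $\frac1t\log|e^{tA}|_W$ tends to the sum of these eigenvalues, each multiplied by the corresponding jump in the dimension of the intersection with $W$. This sum equals $(s_1-s_2)\chi_z(W)+s_2\chi_\lambda(W)$. Hence
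$$\lim_{t\to\infty}\tfrac1t f(e^{tA})=(s_1-s_2)\chi_z(\mu)+s_2\chi_\lambda(\mu)>0 .$$

The function $t\mapsto f(e^{tA})$ vanishes at $0$. It is convex, since each $|e^{tA}|_W^2$ is a positive combination of exponentials. For each unit $A$ it is positive at some $t_0>0$. It is then positive for all nearby $A$ and all $t\ge t_0$. By compactness, $f(e^A)>0=f(I)$ outside a bounded subset of $\mathfrak p$, and the minimum is attained. ∎

**LEMMA 3.4.** *For each point or line $Z$ there are a thin set $F$ and a number $M>0$ such that $\chi_Z(\mu)\ge M\,(1-2\mu(F))$.*

**Proof.** We use (2.1) throughout.

Suppose $Z=z$ is a point. Let $F$ consist of the flags with $x\perp z$. Off $F$ we have $\chi_z(x)=\chi_z(\ell)=1$, and both numbers are always $\ge-1$. So the inequality holds with $M=c_1+c_2$. To see that $F$ is thin, put into $F_X$ the flags with $z\subset\ell$ and $x\neq z$. For these, $\ell=x+z$ is determined by $x$. For the remaining flags of $F$, the point $x$ is determined by $\ell$. Namely, $x=z$ if $z\subset\ell$, and $x=\ell\cap z^\perp$ otherwise.

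Suppose $Z=\lambda$ is a line. Let $F$ consist of the flags with $\ell\cap\lambda\ne0$. Off $F$ we have $\chi_\lambda(x)=1$ and $\chi_\lambda(\ell)=2$, and these numbers are always $\ge-1$ and $\ge-2$ respectively. So the inequality holds with $M=c_1+2c_2$. Put into $F_Y$ the flags with $x\subset\lambda$ and $\ell\ne\lambda$. For these, $x=\ell\cap\lambda$. For the remaining flags of $F$, the line $\ell$ is determined by $x$. Namely, $\ell=\lambda$ if $x\subset\lambda$, and $\ell=x+(\lambda\cap x^\perp)$ otherwise. ∎

Theorem 3.2 follows at once from the two lemmas.

## 4. Localization.

In this section we show that a graph of type $(\theta,1/3)$ cannot have large average degree on both sides. Note that type $(\theta,1/2)$ implies type $(\theta,1/3)$. Set
$$R=\sqrt{\log|E|},\qquad r_X=\sqrt{\log\frac{|E|}{|X|}},\qquad r_Y=\sqrt{\log\frac{|E|}{|Y|}} .$$

**THEOREM 4.1. (The Angle Theorem).** *Suppose $(X,Y,E)$ is of type $(\theta,1/3)$. Then for all $\alpha,\beta>0$ with $\alpha+\beta=\theta$,*
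$$r_X<R\sin\alpha+4\qquad\text{or}\qquad r_Y<R\sin\beta+4 .$$

**The Process.** Put $S=(R+2)^2$ and $D=|X|+|Y|$. Any representation can be realized in $\mathbf R^D$. Let $K$ be a large integer and $h=2S/K$. Let $\xi_1,\dots,\xi_K$ be independent and uniformly distributed on $\{\pm1\}^D$. The probability space is finite, so no question of measurability arises. Below, $o(1)$ refers to $K\to\infty$ with everything else fixed.

Each edge and each vertex carries a weight, initially equal to 1. Suppose that before step $j$ we have
$$\sum_eW_e=|E|, \tag{4.1}$$
and let $\mu(e)=W_e/|E|$. If $\mu$ is not $(\alpha,\beta)$-balanced, the process *stops* and the weights never change again. Otherwise choose a representation with $\sum\mu(e)m_e=0$, depending only on $\xi_1,\dots,\xi_{j-1}$, and multiply
$$
\begin{aligned}
W_e&\quad\text{by}\quad1+\sqrt h\,\langle m_e,\xi_j\rangle,\\
W_x&\quad\text{by}\quad1+\sqrt h\,\cos\alpha\,\langle u_x,\xi_j\rangle,\\
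W_y&\quad\text{by}\quad1+\sqrt h\,\cos\beta\,\langle u_y,\xi_j\rangle .
\end{aligned}
$$
For large $K$ these factors are positive. Because $\mu$ is balanced, (4.1) is preserved exactly. Each weight is a martingale, and so has expectation 1.

From now on $W$ and $\mu$ denote the final weights and the final measure.

**LEMMA 4.2.** *Let $\Omega$ be the event that all $K$ steps are carried out. Then $\mathbf P(\Omega)\le e^{-1}+o(1)$.*

**Proof.** Fix $0<t<1$. For a unit vector $m$, Taylor's formula gives
$$\mathbf E\,(1+\sqrt h\langle m,\xi_j\rangle)^{1-t}=1-\tfrac12t(1-t)h+O(h^{3/2}),$$
uniformly in $m$. Whether step $j$ is carried out is decided before $\xi_j$ is drawn. So by induction on the steps,
$$\mathbf E\,[\,W_e^{1-t}\,\mathbf 1_\Omega\,]\le\exp\bigl(-t(1-t)S+o(1)\bigr).$$
By (4.1) we have $W_e\le|E|^tW_e^{1-t}$. Therefore
$$\mathbf P(\Omega)=\frac1{|E|}\sum_e\mathbf E\,[W_e\mathbf 1_\Omega]\le\exp\bigl(tR^2-t(1-t)S+o(1)\bigr).$$
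Take $t=(S-R^2)/2S$. Then
$$tR^2-t(1-t)S=-\frac{(S-R^2)^2}{4S}=-\frac{4(R+1)^2}{(R+2)^2}\le-1 .\qquad∎$$

**LEMMA 4.3.** *Suppose $r_X\ge R\sin\alpha+4$. Let $F_X\subset E$ be any random set with at most one edge at each vertex of $X$. Then $\mathbf E\,\mu(F_X)\le e^{-4}+o(1)$. The same holds with $Y,\beta$ in place of $X,\alpha$.*

**Proof.** Fix $t>0$ and an edge $e=(x,y)$. At a step which is carried out, put $a=\langle m_e,\xi_j\rangle$ and $b=\cos\alpha\,\langle u_x,\xi_j\rangle$. Given the past, these have mean zero, and by (3.1)
$$\mathbf E\,a^2=1,\qquad\mathbf E\,b^2=\mathbf E\,ab=\cos^2\alpha .$$
Hence
$$\mathbf E\,(1+\sqrt h\,a)^{1+t}(1+\sqrt h\,b)^{-t}=1+\tfrac12t(1+t)\,h\sin^2\alpha+O(h^{3/2}).$$
After the process stops, the corresponding factor is 1. With $s=\sqrt S\sin\alpha$ we obtain
$$\mathbf E\,[\,W_e^{1+t}W_x^{-t}\,]\le\exp\bigl(t(1+t)s^2+o(1)\bigr).$$

Now apply Hölder's inequality to the sum and the expectation together. Since each $x$ occurs at most once in $F_X$,
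$$\mathbf E\sum_{e\in F_X}W_e\le\Bigl(\mathbf E\sum_{e=(x,y)\in E}W_e^{1+t}W_x^{-t}\Bigr)^{\frac1{1+t}}\Bigl(\mathbf E\sum_{x\in X}W_x\Bigr)^{\frac t{1+t}} .$$
The last expectation equals $|X|$. Dividing by $|E|$ gives
$$\mathbf E\,\mu(F_X)\le\exp\Bigl(ts^2-\frac t{1+t}\,r_X^2+o(1)\Bigr).$$
By hypothesis $r_X-s\ge4-2\sin\alpha\ge2$. The choice $t=r_X/s-1$ turns the exponent into $-(r_X-s)^2+o(1)$. ∎

**Proof of Theorem 4.1.** Suppose both inequalities fail. Off $\Omega$ the final measure is not balanced. So there is a thin set $F_X\cup F_Y$ of mass at least $1/3$. On $\Omega$ take both sets to be empty. Then
$$\tfrac13\bigl(1-\mathbf P(\Omega)\bigr)\le\mathbf E\,\mu(F_X)+\mathbf E\,\mu(F_Y).$$
Letting $K\to\infty$ gives $\frac13(1-e^{-1})\le2e^{-4}$, which is false. ∎

## 5. Rays with Many Points.

We first put the conclusion of the Angle Theorem into a convenient form.

**LEMMA 5.1.** *If $0\le\alpha\le\pi/4$ and $r_X\le R\sin\alpha+4$, then $R\cos\alpha\le\sqrt{\log|X|}+10$.*

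**Proof.** Since $\sin\alpha\le\cos\alpha$,
$$\log|X|=R^2-r_X^2\ \ge\ R^2\cos^2\alpha-8R\cos\alpha-16=(R\cos\alpha-4)^2-32 .$$
Now use $4+\sqrt{32}<10$. ∎

**THEOREM 5.2.** *For all $2\le k\le n$,*
$$\sqrt{\log T(n,k)}+\sqrt{\log k}\ \le\ \sqrt{2\log n}+19 .$$

**Proof.** Let $Y$ be a set of $T=T(n,k)$ lines on the quadric, each containing at least $k$ of $n$ given points. Mark exactly $k$ of these points on each line, and let $E$ be the resulting set of flags. Then
$$|X|\le n,\qquad r_Y=\sqrt{\log k},\qquad R^2=\log T+\log k .$$
By Theorem 3.2, the Angle Theorem applies with $\theta=\pi/4$. There are three cases.

1) *Suppose $r_Y\le4$.* Then the assertion follows from $T\le n^2$.

2) *Suppose $r_Y\ge4+R/\sqrt2$.* The second alternative of Theorem 4.1 fails for every $\beta<\pi/4$. Letting $\alpha\to0$ gives $r_X\le4$. Thus $R^2\le\log n+16$, and
$$\sqrt{\log T}+\sqrt{\log k}\le\sqrt2\,R\le\sqrt{2\log n}+4\sqrt2 .$$

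3) *In the remaining case* define $\beta\in(0,\pi/4)$ by $R\sin\beta=r_Y-4$, and put $\alpha=\pi/4-\beta$. The second alternative fails again, so Lemma 5.1 gives $R\cos\alpha\le\sqrt{\log n}+10$. Also $R^2\cos^2\beta\ge R^2-r_Y^2=\log T$. Therefore
$$\sqrt{\log T}+\sqrt{\log k}-4\ \le\ R\cos\beta+R\sin\beta=\sqrt2\,R\cos\alpha\ \le\ \sqrt{2\log n}+10\sqrt2 .$$
Finally, $4+10\sqrt2<19$. ∎

## 6. Rays with Three Points.

Theorem 5.2 says nothing when $k$ is small. In this section we replace the random process by an extremal problem.

**THEOREM 6.1.** *For all $n\ge3$,*
$$T(n,3)\ \le\ 10\,n^2\exp\bigl(-\tfrac1{10}\sqrt{\log n}\,\bigr).$$

**Proof.** Form the graph $(X,Y,E)$ as in §5, with three marked points on each of $T$ lines. Set
$$a=\frac4{5\sqrt{\log n}},\qquad\epsilon=\frac a4,\qquad p=2-\epsilon .$$
Then $p>7/4>2a$, and $n^{\epsilon/2}=\exp(\frac1{10}\sqrt{\log n})$. Suppose, for a contradiction, that $T>10\,n^{2-\epsilon/2}$.

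*Step 1. The extremal problem.* For $w:X\to[0,\infty)$ and $\ell\in Y$ define
$$\Phi_\ell(w)=\Bigl(\frac13\sum_{\{x,x'\}}(w_xw_{x'})^a\Bigr)^{p/2a},$$
where the sum is over the three pairs of marked points on $\ell$. The function $\Phi=\sum_\ell\Phi_\ell$ is continuous and homogeneous of degree $p$. Fix a maximizer $w$ of $\Phi$ on the simplex $\sum w_x=1$. Comparison with constant weights gives
$$\Phi(w)\ge Tn^{-p}>10\,n^{\epsilon/2}. \tag{6.1}$$

Consider the following random choice. First pick a line $\ell$ with probability $\nu(\ell)=\Phi_\ell(w)/\Phi(w)$. Next pick one of its three pairs, with probability $\pi_\ell\{x,x'\}$ proportional to $(w_xw_{x'})^a$. Finally pick one of the two points of that pair, each with probability $1/2$. Let $\mu$ be the law of the resulting flag.

*Step 2. The measure $\mu$ is balanced.* Let $M_\ell$ be the largest of the three products $w_xw_{x'}$ on $\ell$. Distinct lines have no pair in common, so $\sum M_\ell\le1$. By Hölder's inequality, for any $Y'\subset Y$,
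$$\sum_{\ell\in Y'}M_\ell^{p/2}\le|Y'|^{\epsilon/2}. \tag{6.2}$$
Since $\Phi_\ell\le M_\ell^{p/2}$, it follows from (6.1) that
$$\nu(Y')<\tfrac1{10}\qquad\text{whenever }|Y'|\le n. \tag{6.3}$$

Call a line in the support of $\nu$ *lopsided* if one of its pairs has $\pi_\ell<1/4$. Its most likely pair then has $\pi_\ell>3/8$. Hence
$$\Phi_\ell\le(8/9)^{p/2a}M_\ell^{p/2}\le n^{-\epsilon/2}M_\ell^{p/2},$$
where we used $\frac78\cdot\frac54\cdot\log\frac98>\frac1{10}$. There are at most $n^2$ lines. So (6.1) and (6.2) give
$$\nu(\text{lopsided lines})<\tfrac1{10}. \tag{6.4}$$

Given $\ell$, each marked point is chosen with probability at most $1/2$. If $\ell$ is not lopsided, this probability is at most $3/8$. Now let $F_X\cup F_Y$ be thin. By (6.4) we have $\mu(F_Y)<\frac38+\frac1{80}$. The set $F_X$ involves at most $n$ lines, so $\mu(F_X)<\frac1{10}$ by (6.3). The total is less than $1/2$.

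By Theorem 3.2 with $\alpha=0$, there is a $\pi/4$-representation such that
$$\sum\mu(x,\ell)\,u_x=0. \tag{6.5}$$

*Step 3. The second variation.* For $f:X\to\mathbf R$, let $\hat f=\frac12(f(x)+f(x'))$ be its average over the chosen pair. Let $\bar f$ be the expectation of $\hat f$ given $\ell$. Then
$$\frac{\Phi(we^{tf})}{\Phi(w)}=\sum_\ell\nu(\ell)\bigl(\mathbf E_{\pi_\ell}\,e^{2at\hat f}\bigr)^{p/2a}\ \le\ \Bigl(\sum_xw_xe^{tf(x)}\Bigr)^p ,$$
by maximality and homogeneity. Equality holds at $t=0$. Take logarithms and expand in $t$. The first order terms show that $w$ is the law of the chosen point. The second order terms give
$$p\,\mathrm{Var}\,\bar f+2a\,\bigl(\mathbf E\hat f^{\,2}-\mathbf E\bar f^{\,2}\bigr)\le\mathrm{Var}_w f .$$
Apply this to each coordinate of $x\mapsto u_x$ and add. All the means vanish by (6.5), so
$$(p-2a)\,\mathbf E|\bar u|^2+2a\,\mathbf E|\hat u|^2\le1. \tag{6.6}$$

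*Step 4. The contradiction.* Every convex combination of the three vectors $u_x$ on a line $\ell$ has inner product $1/\sqrt2$ with $u_\ell$. Its squared length is therefore at least $1/2$. This applies to $\bar u$, to each $\hat u$, and to $\frac13\sum u_x$. The last case gives
$$\sum_{\text{three pairs}}|\hat u|^2=\frac14\Bigl(3+\Bigl|\sum u_x\Bigr|^2\Bigr)\ \ge\ \frac32+\frac38 .$$
So on a line which is not lopsided, the mean of $|\hat u|^2$ is at least $\frac12+\frac14\cdot\frac38$. By (6.4), the left side of (6.6) is at least
$$\frac{p-2a}2+2a\Bigl(\frac12+\frac9{10}\cdot\frac3{32}\Bigr)=1-\frac a8+\frac{27a}{160}>1 .\qquad∎$$

## 7. Examples and Sharpness.

Throughout this section $\sigma=\log n$ and $\kappa=\log k$. The first example is Behrend's construction [B]. The second is a lattice configuration of the kind studied in [SZ].

**EXAMPLE 7.1.** Let $d,N\ge1$. By the pigeonhole principle, at least $N^{d-2}/d$ of the vectors $v\in\{1,\dots,N\}^d$ have a common length $\rho$. Take the $n_0=k(2kN)^d$ points
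$$\{0,\dots,2kN-1\}^d\times\{0,\rho,\dots,(k-1)\rho\}\ \subset\ \mathbf R^{d,1}.$$
For each such $v$ and each $y\in\{0,\dots,kN-1\}^d$, the $k$ points $(y+iv,\,i\rho)$, $0\le i<k$, belong to this set and lie on a light ray. These rays are distinct. Their number is at least
$$\frac{(kN)^dN^{d-2}}d=\frac{n_0^2}{d\,k^2\,(4k)^dN^2}.$$

Given $3\le k\le n^{1/100}$, choose
$$d=\bigl\lceil\sqrt{2\sigma/\kappa}\,\bigr\rceil,\qquad N=\bigl\lfloor(n/k)^{1/d}/2k\bigr\rfloor .$$
We have $\kappa+d\log2k\le3\kappa+2\sqrt{2\sigma\kappa}\le\sigma$, so $N\ge1$. Consequently $2^{-d}n\le n_0\le n$ and $N\le n^{1/d}$. This gives
$$\log\frac{n^2}{T(n,k)}\ \le\ d\log(16k)+\frac{2\sigma}d+2\kappa+\log d\ \le\ 2\sqrt{2\sigma\kappa}\,\Bigl(1+\frac2\kappa\Bigr)+3\kappa+4. \tag{7.1}$$

**EXAMPLE 7.2.** Fix $d\ge2$. Constants in this example depend on $d$. Write the Lorentz form as $|y|^2-st$, with $(s,t,y)\in\mathbf R\times\mathbf R\times\mathbf R^{d-1}$. We claim that for large integers $H$ there are at least $cH^{d-1}/\log H$ primitive integer null vectors with entries in $[0,dH]$ and with $s>H/4$.

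For $d=2$ take $(i^2,j^2,ij)$, where $i,j\le\sqrt H$ are coprime positive integers and $i>\sqrt H/2$. For $d\ge3$ let $s\in(H/2,H]$ be a prime congruent to 1 mod 4. There are at least $cH/\log H$ of these. Modulo $s$ the form $y_1^2+y_2^2$ takes every value at least $s-1$ times. Hence at least $s^{d-3}(s-1)-1$ non-zero vectors $y\in\{0,\dots,s-1\}^{d-1}$ have $|y|^2$ divisible by $s$. Setting $t=|y|^2/s$ proves the claim.

Now take the points $\{0,\dots,2dkH\}^{d+1}$. A ray in one of these directions through a point of $\{0,\dots,dkH\}^{d+1}$ is $k$-rich. It contains at most $4dk+1$ points of the smaller box. So there are at least $c(kH)^{d+1}H^{d-1}/(k\log H)$ rich rays. With $H=\lfloor n^{1/(d+1)}/3dk\rfloor$ we have used at most $n$ points. Provided $H$ is large, we obtain
$$T(n,k)\ \ge\ \frac{c\;n^{2d/(d+1)}}{k^d\log n}. \tag{7.2}$$

**THEOREM 7.3.**

a) *There are absolute constants $c,C>0$ such that, for $n$ large and $3\le k\le n^{1/100}$,*
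$$n^2e^{-C\sqrt{\sigma\kappa}}\le T(n,k)\le n^2e^{-c\sqrt{\sigma\kappa}} .$$

b) *If $k\to\infty$ and $k=n^{o(1)}$, then $T(n,k)=n^2\exp\bigl(-(2\sqrt2+o(1))\sqrt{\sigma\kappa}\,\bigr)$.*

c) *For fixed $d\ge2$ and $k=\lceil n^{2/(d+1)^2}\rceil$ one has $T(n,k)=n^{2d^2/(d+1)^2+o(1)}$, and this exponent is attained in $\mathbf R^{d,1}$.*

**Proof.** Theorem 5.2 says that
$$\log T(n,k)\le\bigl(\sqrt{2\sigma}-\sqrt\kappa+19\bigr)^2. \tag{7.3}$$

The lower bounds in a) and b) follow from (7.1). The upper bound in b) follows by expanding (7.3).

For the upper bound in a), suppose first that $\sqrt\kappa\ge38$. Then the right side of (7.3) is at most
$$2\sigma-\sqrt{2\sigma\kappa}+\kappa/4\ \le\ 2\sigma-\sqrt{\sigma\kappa}.$$
If $\sqrt\kappa<38$, use $T(n,k)\le T(n,3)$ and Theorem 6.1.

In c), the right side of (7.3) is $\bigl(2d^2/(d+1)^2+o(1)\bigr)\sigma$. Since $d\ge2$, the parameter $H$ of Example 7.2 tends to infinity. So (7.2) applies and gives the same exponent. ∎

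## 8. Tangent Spheres and Congruent Copies.

A *$k$-fold tangency* of a family of spheres in $\mathbf R^d$ is a point together with a hyperplane which is tangent there to at least $k$ of the spheres. Let $T_{\rm sph}(n,k)$ be the largest number of these for $n$ distinct spheres, in any dimension.

**COROLLARY 8.1.** *One has $T(n,k)\le T_{\rm sph}(n,k)\le T(2n,k)$. In particular, Theorem 7.3 holds for $T_{\rm sph}$, and the exponent in c) is attained by spheres in $\mathbf R^d$.*

**Proof.** To the sphere with center $c$ and radius $r$ assign the two points $(c,\pm r)$. Suppose the sphere passes through $p$ with unit normal $\pm\nu$. Then one of these two points lies on the ray $\{(p+t\nu,t)\}$. This ray determines the tangency, which gives the second inequality.

Conversely, translate a point set in time so that all times are positive and no two rich rays meet at time zero. Regard the points as spheres. Each $k$-rich ray then gives a $k$-fold tangency, and these occur at distinct points. ∎

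**COROLLARY 8.2.** *Let $A\subset\mathbf R$ have $k\ge3$ elements. Any $n$ points in a Euclidean space of any dimension contain at most $T(kn,k)$ congruent copies of $A$. For fixed $A$ this is $O\bigl(n^2e^{-\sqrt{\log n}/10}\bigr)$.*

*If $A=\{1,\dots,k\}$, where $k\to\infty$ and $k=n^{o(1)}$, the maximum number of copies is*
$$n^2\exp\bigl(-(2\sqrt2+o(1))\sqrt{\log n\,\log k}\,\bigr).$$

**Proof.** Call the point set $P$. A copy of $A$ has the form $\{p+t\nu:t\in A\}$ with $|\nu|=1$. It is determined by the ray $\{(p+t\nu,t)\}$, which is $k$-rich for $P\times A$. The upper bounds now follow from Theorems 6.1 and 7.3, since $\log k=o(\sqrt{\log n\log k})$.

For the lower bound, scale the spatial grid of Example 7.1 by $1/\rho$. Distinct pairs $(y,v)$ give distinct progressions with unit step. ∎

## Appendix A. Other Generalized Polygons.

Let $\mathcal M$ be an irreducible symmetric space of non-compact type and rank two. We use the following standard facts (see [Eb] and [KLM, §§2–3]).

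1) The Tits boundary of $\mathcal M$ is a generalized $m$-gon with $m=3$, $4$ or $6$. That is, it is a bipartite graph of diameter $m$ and girth $2m$. Its edges have length $\pi/m$, and its two kinds of vertices are called points and lines.

2) Any two edges lie in the boundary of a common flat. For each $o\in\mathcal M$, each edge lies in the boundary of a flat through $o$.

3) The Busemann function $b_\xi$ is smooth and convex, and $-\nabla b_\xi$ is the unit vector pointing to $\xi$. Its asymptotic slope along a ray to $\zeta$ is $-\cos\angle(\xi,\zeta)$, where $\angle$ is the Tits distance.

**PROPOSITION A.1.** *Every finite subgraph of this polygon is of type $(\pi/m,1/3)$.*

**Proof.** By 2), the unit vectors at any $o\in\mathcal M$ pointing to the vertices form a $\pi/m$-representation. For $e=(x,y)$, the vector $m_e$ points to the point $\xi_e$ of $e$ at distance $\alpha$ from $x$. So $\mu$ is balanced if $f=\sum\mu(e)\,b_{\xi_e}$ has a minimum. As in Lemma 3.3, this holds if the slope
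$$-\sum\mu(e)\cos\angle(\xi_e,\zeta)$$
is positive for every $\zeta$. By 2), on each edge the slope is the restriction of a linear function on the corresponding Weyl chamber. It therefore suffices to consider vertices $\zeta$.

Let $F$ be the set of edges whose endpoint farther from $\zeta$ is at graph distance less than $m$ from $\zeta$. Since the girth is $2m$, such an edge is determined by that endpoint. So $F$ is thin. Every other edge has $-\cos\angle(\xi_e,\zeta)\ge\cos(\pi/m)\ge1/2$. The slope is thus at least $\frac12(1-\mu(F))-\mu(F)$, which is positive when $\mu(F)<1/3$. ∎

**THEOREM A.2.** *The number $I$ of incidences between $N$ points and $N$ lines of the polygon satisfies*
$$\log I\ \le\ \frac{\bigl(\sqrt{\log N}+10\bigr)^2}{\cos^2(\pi/2m)} .$$

**Proof.** Apply Theorem 4.1 with $\alpha=\beta=\pi/2m$. Then apply Lemma 5.1, to $X$ or to $Y$. ∎

**REMARK A.3.** For $m=3,4,6$ the exponents of $N$ are
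$$4/3,\qquad4-2\sqrt2=1.171\ldots,\qquad8-4\sqrt3=1.071\ldots$$
The girth alone gives $3/2$, $4/3$ and $6/5$. The case $m=3$ recovers the known exponent of the Szemerédi–Trotter theorem [ST] and its extensions [T], [SoT]. For $m=4$ the exponent lies below the value $6/5$ given for circles by [SSZ], and Example 7.2 shows that for circles it cannot be lowered below $7/6$. The case $m=6$ covers the real and complex split Cayley hexagons.
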